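\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{pb}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gen}[1]{\langle#1\rangle}

\begin{document}

\title[Quadratic normality of threefolds]{The integral threefolds of $\p^5$
which are not quadratically normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integral threefolds of $\p^5$ which are not quadratically normal are
classified, with no assumption on degree or singularities. They form two
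irreducible families: the degeneracy loci of four sections of
$\Omega_{\p^5}(2)$, of degree $7$, and a family of sextics whose general member
is a projection of $\p^1\times\p^1\times\p^1$. Only the former are locally
Cohen--Macaulay. It follows that all integral subvarieties of codimension two
of $\p^n$, $n\ge6$, are quadratically normal.
\end{abstract}

\maketitle

\section*{Introduction}

A complex variety $X\subset\p^n$ is \emph{$k$-normal} if $h^1(\II_X(k))=0$. By
a classical theorem of Severi \cite{Sev}, the projected Veronese surface is the
only integral surface of $\p^4$ which is not $1$-normal, whatever singularities
one allows. One dimension higher, its role is taken by the \emph{Palatini
scroll}, the locus where a general map
$\OO_{\p^5}^{\oplus4}\to\Omega_{\p^5}(2)$ drops rank. Peskine and Van de Ven
conjectured that every other smooth threefold of $\p^5$ is $2$-normal (see
\cite{Sch}). The full analogue of Severi's theorem is Problem~1 of De Poi and
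Mezzetti \cite{DM}:

\begin{pb}
Find all the threefolds of $\p^5$, smooth or not, which are not $2$-normal.
\end{pb}

This is related to the lifting problem: if $X$ lies on no cubic and its general
hyperplane section does, then $X$ is not $2$-normal. In degree $d\ge7$, the
only locally Cohen--Macaulay (\emph{lCM}) threefolds with this stronger
property are the Palatini scroll and its degenerations, by work of Mezzetti and
Roggero (see \cite[Theorem~1]{DM}). De Poi and Mezzetti studied the degrees
$d\le6$. They showed that an lCM threefold of sectional genus $\pi$ is then
$2$-normal, except possibly when $(d,\pi)=(6,1)$ or $(6,2)$, and they
constructed two families of singular sextics with $\pi=1$ which are not
$2$-normal. The existence of further families was left open. Han \cite{Han}
described the normalization and the plane cubics of the examples attached to
Monge--Amp\`ere equations. In arbitrary degree, De Poi, Mezzetti and Sierra
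\cite{DMS} proved that $X$ is $2$-normal if its true triple curve is nonempty
and irreducible.

We solve the Problem for all integral threefolds. By a \emph{sextic del Pezzo
threefold} we mean a normal threefold of $\p^7$ whose general curve section is
an elliptic normal sextic.

\begin{thm}\label{main}
For an integral threefold $X\subset\p^5$ the following are equivalent:
\begin{enumerate}
\item $X$ is not $2$-normal;
\item $X$ lies on no cubic, but its general hyperplane section lies on a cubic
of $\p^4$;
\item $X$ is of one of the following types:
\begin{itemize}
\item[(a)] $X$ is the degeneracy scheme of a map
$\OO_{\p^5}^{\oplus4}\to\Omega_{\p^5}(2)$;
\item[(b)] $X$ is the birational projection of a sextic del Pezzo threefold
from a line disjoint from it, and $X$ lies on no cubic.
\end{itemize}
\end{enumerate}
If they hold, then $h^1(\II_X(2))=1$. In case \textup{(a)}, $(d,\pi)=(7,4)$ and
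$X$ is lCM. In case \textup{(b)}, $(d,\pi)=(6,1)$, $X$ is nonsingular in
codimension one, and $X$ does not satisfy Serre's condition $S_2$.
\end{thm}

The threefolds of type (a) clearly form an irreducible family. The same is true
for type (b):

\begin{thm}\label{family}
The general projection to $\p^5$ of $\p^1\times\p^1\times\p^1\subset\p^7$ is of
type \textup{(b)}. Every threefold of type \textup{(b)} is, as a cycle, a limit
of such projections.
\end{thm}

\begin{cor}\label{lcm}
An integral threefold of $\p^5$ which is lCM, or normal, is $2$-normal unless
it is of type \textup{(a)}.
\end{cor}

\begin{cor}\label{higher}
Every integral subvariety of codimension two of $\p^n$, $n\ge6$, is $2$-normal.
\end{cor}

For smooth $X$, Corollary~\ref{lcm} is the statement conjectured by Peskine and
Van de Ven. Corollary~\ref{higher} was proved for smooth varieties and $n\ge10$
in \cite{PLS}. Theorem~\ref{main} also corrects one assertion of
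\cite[Theorem~3]{DM}: the sextics found there are not lCM (see
Remark~\ref{correction}).

The proof starts from a construction of \cite{DMS}: a section of $\OO_X(2)$ is
interpolated along the trisecant lines, giving an algebraic function on $\p^5$.
From its differential geometry we deduce that the trisecants are cut by a
three-dimensional family of plane cubics, a situation classified for smooth $X$
by Mezzetti and Portelli \cite{MP}. The $4$-secants through a general point of
$X$ then form a planar pencil. This is the property of the congruences of
Temple type \cite{AF,DM}, and here it produces a twisted vector field on $\p^5$
vanishing on $X$.

Section~\ref{s1} contains the preliminaries. In Section~\ref{s2} we prove that
the trisecant lines fill up $\p^5$; this is where the singularities cause most
of the work. The vector field is constructed in Section~\ref{s3}, and the
classification is completed in Section~\ref{s4}.

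\section{Multisecant lines and sections of $\OO_X(2)$}\label{s1}

We work over $\CC$ and write $\p^5=\p(V)$. Embedded tangent spaces are denoted
by $T_xX$. We use three classical results.

\begin{itemize}
\item[(S1)] (Severi \cite{Sev}.) An integral surface of $\p^4$ is linearly
normal unless it is the projected Veronese surface. Consequently integral
subvarieties of codimension two of $\p^n$, $n\ge5$, are linearly normal.
\item[(S2)] (C.~Segre \cite{CS}.) A nondegenerate surface of $\p^4$ with a
two-dimensional family of irreducible plane curves, not lines, is a projection
of the Veronese surface. In particular it has degree at most $4$.
\item[(S3)] (B.~Segre \cite{BS}.) Let an irreducible family of lines of
dimension at least $2k-3$ sweep out a variety $Z$ of dimension $k$. Then $Z$ is
linear, or $Z$ is a quadric, or the lines are those contained in the members of
a one-dimensional family of $\p^{k-1}$'s.
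\end{itemize}

\emph{Until Subsection~\textup{\ref{end}}, $X\subset\p^5$ is an integral
threefold of degree $d$, and $s\in H^0(\OO_X(2))$ is not the restriction of a
quadratic form.} Let $S\supset C$ be general surface and curve sections of $X$,
and $\pi=p_a(C)$.

\begin{lem}\label{basic}
$X$ is not a cone, $d\ge5$, and neither $X$ nor $C$ lies on a quadric. The map
$H^1(\II_X(2))\to H^1(\II_C(2))$ is injective.
\end{lem}

\begin{proof}
The coordinate ring of $X$ has depth one, so $X$ is not degenerate, not a cone
and not a complete intersection. A quadric containing $X$ would therefore have
rank $3$ or $4$, and coordinate ring $B_0[x]$ with $B_0$ normal. Every
divisorial ideal of this ring is isomorphic to one extended from $B_0$, so it
has depth at least $3$. The ring of $X$ would then have depth at least $2$.

By (S1), $H^1(\II_X(2))$ injects into $H^1(\II_S(2))$. The projected Veronese
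surface is $2$-normal, so $S$ is linearly normal. Hence $H^1(\II_S(2))$ injects
into $H^1(\II_C(2))$, and quadrics lift from $C$ to $X$. Finally, space curves
of degree at most $4$ are $2$-normal \cite{GLP}.
\end{proof}

\begin{lem}\label{surf}
\begin{enumerate}
\item $X$ has no two-dimensional family of irreducible surfaces each spanning a
$\p^3$.
\item If two one-dimensional families of planes, possibly equal, cover $X$,
their general members do not meet in a line.
\item Suppose that $X$ is not covered by planes, and let $x\in X$ be general.
Then finitely many lines of $X$ pass through $x$, the Gauss image of $X$ has
dimension at least $2$, and the tangent lines at $x$ meeting $X$ in length at
least $3$ form a family of dimension at most $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply (S2) to $S$.

(2) Otherwise $S$ has two families of lines, every line of the first meeting
every line of the second. As $S$ is nondegenerate, no two lines of the first
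are skew. So the corresponding planes meet pairwise in lines, and $X$ is a cone
or is degenerate.

(3) The first two claims follow from (S3) and from the linearity of Gauss
fibres. The second fundamental form is nonzero, so for the last claim it
suffices to show that $T_xX\cap X$ contains no surface. A fixed surface would
make $X$ a cone. A moving one is not a plane, so it spans $T_xX$, against (1).
\end{proof}

Let $\cA_k$ be the projective scheme of the tuples $(\ell,x_1,\dots,x_k)$, where
$\ell$ is a line and the divisor $x_1+\dots+x_k$ of $\ell$ is a subscheme of
$X$. We use the same letter for a tuple and for its divisor. A \emph{family} is
an irreducible closed subvariety of $\cA_k$. It is \emph{filling} if its lines
cover $\p^5$, and \emph{true} if its general member has distinct points.

We recall the count of foci. Let $\ell=\p(U)$, and let
$T\subset\operatorname{Hom}(U,V/U)=H^0(N_\ell)$ be the tangent space to a smooth
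$m$-dimensional germ of a family of lines. It generates a subsheaf
$N'\subset N_\ell=\OO(1)^{\oplus4}$, of some rank $r$ and of degree at least
$m-r$. A \emph{focus} is a point of $\ell$ where the evaluation of $T$ has rank
less than $r$. The saturation of $N'$ has degree at most $r$, so
\begin{equation}\label{foci}
\text{there are at most $2r-m$ foci, counted with their coranks.}
\end{equation}

\begin{lem}\label{focal}
Let $(\ell,x_1,\dots,x_k)$ be general in a true filling family of dimension
$8-k$, where $k=3$ or $4$. Then every $x_i$ is a general point of $X$, and
$\ell\cap X=\sum x_i$ as schemes. Let $\alpha_i\in V^*$ define the hyperplane
$\gen{\ell,T_{x_i}X}$, and let $t$ be an affine coordinate on $\ell$ with value
$t_i$ at $x_i$.
\begin{enumerate}
\item If $k=3$, the $\alpha_i$ are independent and
$T=\{\delta:\alpha_i(\delta(x_i))=0\text{ for all }i\}$.
\item If $k=4$, then $T$ has a basis $(t-t_i)e_i$, where the $e_i$ form a basis
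of $V/U$ and $\alpha_i(e_i)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Here $r=4$ and $2r-m=k$. Every point of $\ell\cap X$ is a focus. It has corank
one only if it moves in three dimensions and $\ell$ is not tangent to $X$
there. This gives the first assertions, and shows that $N'$ is the kernel of
$(\alpha_i)\colon N_\ell\to\bigoplus\CC_{x_i}$. For $k=3$, $N'$ is globally
generated of degree one, so $h^0(N')=5$ and $h^0(N'(-1))=1$. This is (1). For
$k=4$, the evaluation is a pencil of maps $T\to V/U$ with four distinct
eigenvalues, and (2) is its diagonalization.
\end{proof}

For $\tau\in\cA_3$, let $s_\tau\in H^0(\OO_\ell(2))$ be the unique form which
agrees with $s$ on $\tau$. For $\beta\in\cA_4$, the obstruction to extending
$s|_\beta$ to $\ell$ lies in
\[
H^1(\OO_\ell(2)(-\beta))=H^0(T_\ell(2)(-\beta))\otimes H^1(\Omega_\ell)
=H^0(T_\ell(2)(-\beta)).
\]
It is thus a twisted vector field $v_\beta\in H^0(T_\ell(2))$ vanishing on
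$\beta$. Both constructions commute with arbitrary base change.

\begin{lem}\label{finite}
A family $\cB\subset\cA_4$ on which $v_\beta\not\equiv0$ has dimension at most
$4$. If its dimension is $4$, it is filling.
\end{lem}

\begin{proof}
Fix $p\in\p^5$. The members whose line contains $p$ form a projective scheme,
and $\beta\mapsto v_\beta(p)$ maps it to a vector space. So it takes finitely
many values. A nonzero value determines the line, which is not contained in $X$
and so carries finitely many $\beta$. Hence the universal line over $\cB$ maps
generically finitely to $\p^5$.
\end{proof}

For a family $\cT\subset\cA_3$, with universal line $P_\cT$, let $Y$ be the
image of $(\tau,p)\mapsto s_\tau(p)$ in the total space of $\OO_{\p^5}(2)$
(compare \cite{DMS}). It is complete, hence finite over $\p^5$.

\begin{prop}\label{trace}
A filling family $\cT\subset\cA_3$ of dimension at least $5$ has dimension
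exactly $5$. Moreover there is a filling family $\cB\subset\cA_4$ of dimension
$4$ whose general member $\beta$ satisfies
\begin{equation}\label{over}
(\ell,x_1,x_2,x_3)\in\cT,\qquad x_4\notin\{x_1,x_2,x_3\},\qquad v_\beta\neq0,
\end{equation}
and has $x_4$ general in $X$.
\end{prop}

\begin{proof}
The hypersurface $Y$ has an equation $y^k+a_1y^{k-1}+\dots+a_k=0$, with $a_i$ a
form of degree $2i$. If all its roots over $X$ were equal to $s$, then
$s=-a_1/k$ on $X$. So $Y$ contains a threefold dominating $X$ on which
$y\not\equiv s$. All fibres of $P_\cT\to Y$ have dimension at least
$\dim\cT-4$. We obtain a family, of dimension at least $\dim\cT-1$, of pairs
$(\tau,x_4)$ with $x_4$ general in $X$ and $s_\tau(x_4)\ne s(x_4)$. Now apply
Lemma~\ref{finite}.
\end{proof}

\section{Trisecant lines filling up the space}\label{s2}

\begin{thm}\label{fill}
There is a true filling family $\cT\subset\cA_3$ of dimension $5$.
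\end{thm}

For smooth surfaces of $\p^4$, the trisecants which do not fill up the space
were studied by Severi \cite{Sev} and Aure \cite{Aur}. As they do, we look at
the hypersurface which these lines sweep out. \emph{Throughout this section we
assume that Theorem~\textup{\ref{fill}} is false.}

Consider a true component of $\cA_3$ of dimension at least $5$, whose general
line is not in $X$ and on which $x_1$ sweeps out $X$. Its lines sweep out a
hypersurface containing $X$. By (S3) and Lemma~\ref{basic}, they are the lines
of a one-dimensional family of $3$-spaces $L_t$. We call $\{L_t\}$ a
\emph{scroll}; there are finitely many of them. Let $W_t$ be the
two-dimensional part of $X\cap L_t$. For general $t$, the triples of the
component which correspond to $L_t$ lie on $W_t$, since a general line of $L_t$
meets $X$ only there.

Call $(\ell,x_1,x_2,x_3)\in\cA_3$ \emph{admissible} if $\ell\not\subset X$, the
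point $x_1$ is general in $X$, and either the three points are distinct, or
$x_1=x_2\ne x_3$ and $X$ is not covered by planes. Near such a point, $\cA_3$
is cut out in a smooth $11$-fold by a condition of pure codimension $4$ on
$x_1+x_2$ and one of pure codimension $2$ on $x_3$. So every component through
it has dimension at least $5$, and it is true by Lemma~\ref{surf}(3).
Therefore
\begin{equation}\label{seed}
\text{an admissible triple lies on $W_t$, for a general member $L_t$ of a
scroll.}
\end{equation}

\begin{lem}\label{noplanes}
$X$ is not covered by planes.
\end{lem}

\begin{proof}
Let $\{P_a\}$ be an irreducible one-dimensional family of planes covering $X$.

Suppose first that all $P_a$ meet a fixed plane $\Pi$ in lines. The projection
from $\Pi$ maps $X$ to a plane curve $\bar X$, of degree at least $3$. Take
planes $P_a,P_b,P_c$ over three points of $\bar X$ on a general line, and a
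general $x_1\in P_a$. The line $\gen{x_1,P_b}\cap P_c$ is not in $\Pi$, by
Lemma~\ref{surf}(2). So there is an admissible triple over the three points.
These triples lie over a two-dimensional family of lines of $\p^2$, so by
\eqref{seed} the general member $L_t$ of some scroll maps onto $\p^2$. It meets
$\Pi$ in a point $\sigma$, and $W_t$ must be the cone over $\bar X$ with vertex
$\sigma$. The general ruling of this cone lies in some $P_a$. Hence all $P_a$
contain $\sigma$, and $X$ is a cone, a contradiction.

Suppose now that there is no such $\Pi$. We claim that three general planes
$P_a,P_b,P_c$ carry an admissible triple consisting of general points of $X$.
If they are disjoint, take a general transversal. It is not in $X$, because the
transversals sweep out a Segre threefold, of degree $3$. Otherwise
$P_a\cap P_b$ is a point $p_{ab}$, which describes a curve in $P_a$ as $b$
varies, since $X$ is not a cone. If these curves were lines, they would meet
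pairwise without being concurrent, and would lie in a plane $\Pi$. So the
chords $\gen{p_{ab},p_{ac}}$ are general lines of $P_a$. The planes
$\gen{p_{ab},p_{ac},p_{bc}}$ then vary in at least two dimensions, so they are
not in $X$. A general line in one of them proves the claim.

Apply \eqref{seed}. At least one of $a,b,c$ is independent of $t$, and the
corresponding point depends on three parameters. Hence $L_t\cap P_a$ is a line
for general $(t,a)$.

If the planes meet, the lines $L_t\cap P_a$ and $L_t\cap P_b$ are not skew, for
otherwise all $L_t$ would lie in the hyperplane $\gen{P_a,P_b}$. So $L_t$
contains all the points $p_{ab}$, hence all the planes $P_a$, which is absurd.

If the planes are disjoint, write $V=\CC^2\otimes K$, with $P_a,P_b,P_c$ of the
form $\p(e\otimes K)$. Then $L_t=\p(\CC^2\otimes K_t)$ with $\dim K_t=2$. The
$K_t$ do not form a pencil, since $X$ is not on a quadric. A fourth general
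plane is the graph of an endomorphism of $K$ which preserves all the $K_t$, and
so is scalar. Then $X$ is the Segre threefold, a contradiction.
\end{proof}

\begin{lem}\label{novertex}
The projection of $X$ from any plane $\Pi$ is dominant.
\end{lem}

\begin{proof}
Otherwise its image is a curve $\bar X$ of degree at least $3$. For general
$a\in\bar X$, let $X_a$ be the closure of the fibre. It is a surface of the
$3$-space $\gen{\Pi,a}$, with no plane components. Take a general $x\in X_a$,
and a point $b\neq a$ of $\bar X$ on the tangent line at $a$; then $b$ is also
general. The plane $P=T_xX\cap\gen{\Pi,b}$ meets $\Pi$ in the line
$T_xX_a\cap\Pi$. This line varies with $x$, so it is not in $X_b$.

Let $y$ be a general point of any component of $P\cap X_b$. Then $(x,x,y)$ is
admissible, so $x,y\in W_t$ for some scroll. Now $L_t\not\supset\Pi$, because
$a\ne b$. Nor is $L_t\cap\Pi$ a line, because $W_t$ would then consist of
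planes. So $L_t\cap\Pi$ is a point $\sigma_t$, and $W_t$ is the cone over
$\bar X$ with vertex $\sigma_t$. Since $\sigma_t\in T_xX$, our component is the
line $L_t\cap\gen{\Pi,b}$. The point $\sigma_t$ moves, as $X$ is not a cone.
The cones $W_t$ cover $X$, so the general $X_b$ is irreducible and is ruled by
the lines $L_t\cap\gen{\Pi,b}$.

We claim that all $L_t$ contain a common plane. Suppose first that the $X_a$
are not smooth quadrics. Then a single line of $X_a$ passes through $x$, and
its intersection with $\Pi$ defines a rational map from $X$ to a curve. The
cone $W_t$ is the unique component through $x$ of a fibre of this map. So
$P\cap X_b$ is supported on one general ruling. At a general point of a
nonplanar surface, plane sections have multiplicity at most $2$. Hence $X_b$ is
a quadric cone. Its vertex lies on all $L_t$, and therefore not on $\Pi$. Thus
$\bigcap L_t$ maps onto $\p^2$, as claimed.

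If $X_b$ is a smooth quadric, then $P\cap X_b$ consists of lines of opposite
rulings, which come from two scrolls $\{L_t\}$ and $\{L'_u\}$. For general
$t,u$, the space $L_t\cap L'_u$ contains a point over the general $b$, so it is
a plane. Consider the dual lines in $\p(V^*)$. If the general $L_t^\perp$ were
skew, the $L'^{\perp}_u$ would form a regulus, and $X$ would lie on a quadric.
So the $L_t^\perp$ meet pairwise. They are not concurrent, as $X$ is
nondegenerate, so they are coplanar. This proves the claim.

The common plane is disjoint from $\Pi$, because $\sigma_t$ moves. So $X$ is
the join of two curves in disjoint planes. This is a complete intersection, a
contradiction.
\end{proof}

\begin{lem}\label{noemb}
$X$ does not have embedding dimension $5$ along a surface $\Sigma$.
\end{lem}

\begin{proof}
Otherwise the triples $(\sigma,\sigma,x)$, with $\sigma\in\Sigma$ and $x\in X$,
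form a dense subset of a five-dimensional family $\cT$. The projection of $X$
from $T_\sigma\Sigma$ is dominant, so $\cT$ is filling by Terracini's lemma.
Take $\cB$ as in Proposition~\ref{trace}, with general member
$(\ell,\sigma,\sigma,x,x_4)$. If $x\ne\sigma$, the triples $(x_4,x,\sigma)$ are
admissible and their lines fill $\p^5$, against \eqref{seed}. So $x=\sigma$,
and the image $D$ of $\cB$ in $\cT$ is a component of the locus $\{x=\sigma\}$.
Its lines are limits of lines $\gen{\sigma_n,x_n}$ with
$\sigma_n,x_n\to\sigma$. Let $\Sigma_0\subset\Sigma$ be swept out by $\sigma$
on $D$. It is not a point, since $\cB$ is filling.

Suppose that $\Sigma_0=\Sigma$. The exceptional divisor of the blow-up of $X$
along $\Sigma$ has finite fibre over a general $\sigma$. So the limit lines
through $\sigma$ lie in finitely many $3$-spaces containing $T_\sigma\Sigma$.
The lines of $D$ through $\sigma$ fill such a $3$-space, and $x_4$ describes a
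surface in it. These surfaces cover $X$, so they are not planes, and the
$3$-spaces fill $\p^5$. This contradicts Lemma~\ref{surf}(1).

Suppose that $\Sigma_0$ is a curve. The lines of $D$ through a general $\sigma$
are then all the lines joining $\sigma$ to $X$. In affine coordinates, write
$x_n-\sigma_n=\epsilon_n(u+o(1))$, and let $w$ be tangent to $\Sigma_0$ at
$\sigma$. Over $\sigma$ the normalization of $\Sigma$ is smooth, and the image
of its differential contains $w$. So for every $\mu\in\CC$ there are points
$\sigma_n+\epsilon_n(\mu w+o(1))$ on $\Sigma$, and $u-\mu w$ is also a limit
direction. As $D$ is a component, these lines belong to $D$. Hence
$T_\sigma\Sigma_0\subset\gen{\sigma,T_xX}$ for general $x\in X$. By Terracini's
lemma the join of $\Sigma_0$ and $X$ is not $\p^5$, although $\cB$ is filling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fill}]
Project $C$ from a general point $x$ onto a plane curve $\bar C$. A subscheme
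of length two in a fibre gives a triple $(x,x_2,x_3)$. Its line lies in a
general $\p^3$ through $x$, so the triple is general in a component of $\cA_3$
of dimension at least $5$. By Lemma~\ref{surf}(3), $x_2,x_3\neq x$, and if
$x_2=x_3$ this point does not sweep out $X$. It would then sweep out a surface,
and all lines joining it to $X$ would be tangent there, against
Lemma~\ref{noemb}. So the component is true, and comes from a scroll.

Let $L_1,\dots,L_N$ be the members of scrolls through $x$, and let $\ell_j$ be
their traces on $\gen C$. We have shown that $C\to\bar C$ is an isomorphism
away from the $\ell_j$. By Lemma~\ref{novertex}, the surfaces $W_t$ have no
fixed component, and two general members of a scroll meet only in a line. By
Lemma~\ref{surf}(3), $L_t$ is not the tangent space to $X$ along a component of
$W_t$. So $\ell_j$ meets $C$ transversally in $e_j\ge3$ general points. It is a
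general ruling of a ruled surface $R_j$ whose general rulings are skew.

The image of $\ell_j$ is a point of $\bar C$ with $e_j-1$ smooth branches. If
$R_j$ is not developable, their tangents are distinct. Otherwise $R_j$ is a
tangent surface $\gamma(u)+w\gamma'(u)$, where
$\gamma=(u,u^2+\cdots,u^3+\cdots)$ and $\ell_j$ is given by $u=0$. The points of
$C\cap\ell_j$ have $w\ne0$, by transversality. If $x$ has parameter $w_0$, the
branch with parameter $w$ has an equation
\[
z_2=\frac{3(w-w_0)}{4w}\,z_1^2+\cdots,
\]
so any two branches meet with multiplicity $2$. In both cases the conductor has
the same exponent $n_j$ on all the branches. Hence
\begin{equation}\label{genus}
2\pi-2=(d-1)(d-4)-\sum n_j(e_j-1).
\end{equation}

Let $\tilde S$ be the blow-up of $S$ at $x$, with exceptional curve $\epsilon$.
No line of $S$ passes through $x$, so the projection $\phi$ from $x$ is finite
and birational from $\tilde S$ onto a surface of degree $d-1$. On the smooth
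locus of $\tilde S$ we have $K=(d-5)\phi^*H-\Delta$, where $\Delta$ is the
conductor. Restricting to $C$ shows that $\Delta=\sum n_j\tilde E_j$, where
$\tilde E_j$ is the strict transform of the plane curve cut by $L_j$ on $S$.
That curve is smooth at $x$. Intersecting with $\epsilon$ gives
$\sum n_j=d-4$. With $k=d-\max e_j$, formula \eqref{genus} yields
\[
2\pi-2\ge(d-4)k.
\]

Take $j$ with $e_j$ maximal. The projections from two general rulings of $R_j$
give a map $C\to\p^1\times\p^1$ of bidegree $(k,k)$. It is birational onto its
image. Indeed, otherwise the projections from infinitely many rulings would
factor through one covering of degree at least $2$. Infinitely many chords of
$C$ would then meet all the rulings, and $C$ would lie on a quadric. Therefore
$2\pi-2\le2k(k-2)$. It follows that $k\ge d/2$, and then that
$\pi\ge(d-2)^2/4$. By Castelnuovo's theorem $C$ lies on a quadric, against
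Lemma~\ref{basic}.
\end{proof}

\section{Plane cubics and a first order congruence}\label{s3}

Let $\cT\subset\cA_3$ be any true filling family of dimension $5$. We replace
it by its normalization, and take the Stein factorization $P_\cT\to Y'\to Y$.
The fibre over a general $y\in Y'$, with image $p\in\p^5$, is irreducible. Its
lines form a curve $\Gamma_y\subset\p(V/p)$. For general $\tau$, let $\Pi_\tau$
be the plane $\alpha_1=\alpha_2=\alpha_3=0$. By Lemma~\ref{focal}(1), it gives
the tangent line to $\Gamma_y$ at $\ell$, for all general $y$ on $\ell$.

The map $P_\cT\to\p^5$ is a submersion along $\ell\setminus\tau$. So near each
point of $\ell\setminus\tau$ the values $s_\tau(p)$ define a holomorphic
function $f$ on $V$, homogeneous of degree $2$. Let $H_p$ be its Hessian and
$F_p$ its third derivative, a symmetric trilinear form on $V/p$. Note that
$F\neq0$: otherwise $f$ is a quadratic form, which equals $s$ at the general
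point $x_1$.

The next lemma is a version of Terracini's lemma.

\begin{lem}\label{hess}
For general $\tau$, the restriction of $df$ to $\ell=\p(U)$ is a linear map
$A_\tau\colon U\to V^*$. Along $\ell$,
\[
H=H_0+\sum_{i=1}^3\frac{c_i\,\alpha_i^2}{t-t_i}
\]
with $H_0$ and the $c_i$ constant. Hence, if $\gamma$ is the direction of
$\ell$, then $F(\gamma,\gamma,\cdot)=0$, and the rank of
$F(\gamma,\cdot,\cdot)$ is the number of nonzero $c_i$.
\end{lem}

\begin{proof}
Let $\cM\subset V\otimes\OO_\ell(1)$ be the subsheaf defined by
$\alpha_i(\delta(x_i))=0$. It is generated by its global sections, which are
the maps $\delta\colon U\to V$ lifting tangent vectors of $\cT$. For such a
$\delta$, the function $df_p(\delta(p))$ is the derivative of a family of
quadratic forms, so it is a quadratic form on $U$. Thus $df$ is regular on
$\cM$.

Take $\delta_i=(t-t_i)e$, with $\alpha_i(e)=1$ and $\alpha_j(e)=0$ for
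$j\ne i$. This deformation fixes $x_i$, since $\ell$ is not tangent to $X$. So
it fixes the value $s(x_i)$, and $df(\delta_i)$ vanishes at $x_i$. Hence
$df(e)$ is regular at $x_i$, and $df$ is a regular section of
$V^*\otimes\OO_\ell(1)$.

Differentiating $df_p=A_\tau(p)$ along $\delta$ shows that $H$ is regular on
$\cM$. So it has at most a simple pole at $x_i$, with a symmetric residue which
kills $\ker\alpha_i$. This is the formula. The last claim follows by
differentiating it in $t$.
\end{proof}

We need to control the lines of $\Gamma_y$ when $y$ tends to a point of $X$.

\begin{lem}\label{chart}
Let $\tau$ be general and $i\in\{1,2,3\}$. There are a closed submanifold $M$
of a ball in a projective space, a linear projection $M\to\p^5$, and a
holomorphic function $\rho$ on $M$, with the following properties.
\begin{enumerate}
\item The line $\ell$ lifts to a line $\ell^\sharp$ of $M$, and $x_i$ to a
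point $x^\sharp\in M$. For general $y\in\ell$ near $x_i$, all the lines of
$\Gamma_y$ lift, in an algebraic way, to lines of $M$ through the corresponding
point $y^\sharp\in\ell^\sharp$.
\item The zero set of $\rho$ maps into $X$, and $\rho|_{\ell^\sharp}$ has a
simple zero at $x^\sharp$.
\item No line of $M$ through $x^\sharp$ is contracted by the projection.
\end{enumerate}
\end{lem}

Here a line of $M$ is a line whose intersection with the ball is nonempty and
lies in $M$.

\begin{proof}
We distinguish cases by the span of $\Gamma=\Gamma_y$. Let $\cD_p\subset V$ be
the vector space spanned by the lines of $\Gamma$. The lines of $\cT$ are
tangent to the distribution $\cD$. The way we prove its integrability in Case~2
is borrowed from Hwang and Mok \cite{HM}.

\smallskip
\emph{Case 1: $\Gamma$ is a line.} Then $\Gamma_y$ is a pencil in $\Pi_\tau$
for $y\in\ell$, so all the lines of $\Pi_\tau$ belong to $\cT$. Take for $M$ a
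neighbourhood of $x_i$ in $\Pi_\tau$. All its lines near $\ell$ meet $X$ near
$x_i$, so $X\cap M$ contains a divisor through $x_i$. Its reduced equation
$\rho$ satisfies (2), since $\ell\cap X$ is reduced.

\smallskip
\emph{Case 2: $\Gamma$ spans a plane.} Consider the bilinear map
$\cD/p\times\cD/p\to V/\cD$ given by $(a,b)\mapsto\partial_ab$, and let $B$ be
any of its components. Since $\Pi_\tau$ is constant along $\ell$, we have
$B(\gamma,\gamma)=B(\gamma,\gamma')=0$ for a local parametrization $\gamma$ of
$\Gamma$. Hence also $B(\gamma',\gamma)=0$. The $\gamma\wedge\gamma'$ span
$\bigwedge^2(\cD/p)$, so $B$ is symmetric and $\cD$ is integrable.

Suppose that all the $B$ vanish. The leaves are then a two-dimensional family
of $3$-spaces. By \eqref{foci} with $(m,r)=(3,2)$, two of the $x_j$ sweep out
surfaces in each leaf. These are planes by Lemma~\ref{surf}(1). They are
distinct, since $\ell\not\subset X$, so they span the leaf. This contradicts
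Lemma~\ref{surf}(2).

So some $B$ is nonzero, and $\Gamma$ is a smooth conic. The cones over
$\Gamma_y$, for $y\in\ell$, sweep out a threefold $Q$ which is the Zariski
closure of a leaf. It is not linear, and the lines through its general point
include a smooth conic. By (S3), $Q$ is a smooth quadric threefold, and all its
lines belong to $\cT$. We conclude as in Case~1, with $Q$ in place of
$\Pi_\tau$.

\smallskip
\emph{Case 3: $\Gamma$ spans a $\p^3$.} We show that this does not occur. Write
$\cD=\ker l$. The cubic $F$ is singular along $\Gamma$, so it vanishes on its
chords. Hence $F(u,u,u)=3\,l(u)Q(u,u)$, with $Q$ vanishing on $\Gamma$. For
$a,u\in\cD$ put $b(a,u)=(\partial_al)(u)$. Then $b(\gamma,\gamma)=0$ on
$\Gamma$. We use the symmetry of the fourth derivative $F_4$ of $f$.

Suppose that $Q|_\cD=0$, so that $F=3l^2m$ with $m\neq0$, and choose $w$ with
$l(w)=1$. If $m|_\cD\ne0$, then $F_4(a,u,u,w)=2b(a,u)m(u)$. So the cubic
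$F_4(u,u,u,w)$ on $\cD$ is singular along $m=0$, and equals $m^2l'$. Then
$ml'=2b(u,u)$ vanishes on $\Gamma$, which forces $l'=0$ and $b=0$. If $m$ is
proportional to $l$, then $F_4(a,u,w,w)$ is a nonzero multiple of $b(a,u)$. It
also equals $(\partial_wF)(a,u,w)=0$, so again $b=0$.

Suppose that $Q|_\cD\ne0$. It has rank at least $3$, since it vanishes on
$\Gamma$. From $F_4(a,u,u,u)=3b(a,u)Q(u,u)$ we see that the quartic $F_4|_\cD$
is singular along $Q=0$, so it is a multiple of $Q^2$. Hence $b=cQ|_\cD$ for a
function $c$. If $c\ne0$, then for $a\in\cD$
\[
\partial_a(H-l^2/c)=\theta(a)\,l^2
\]
for some $1$-form $\theta$. The distribution is integrable, as $b$ is
symmetric, and the left side is a closed form on each leaf. This gives
$\theta(a)Q(a',\cdot)=\theta(a')Q(a,\cdot)$ on $\cD$, so $\theta=0$. Thus
$q=H-l^2/c$ is constant on a leaf, and there $2f(p)=H_p(p,p)=q(p,p)$.

In all cases $\cD$ is integrable, and either the leaves are hyperplanes
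($b=0$), or $f$ agrees with a quadratic form on each leaf. By \eqref{foci} with
$(m,r)=(4,3)$, on the lines of one leaf some $x_j$ sweeps out an open subset of
$X$. So $X$ is degenerate or $s$ is a quadratic form, a contradiction.

\smallskip
\emph{Case 4: $\Gamma$ spans $\p^4$.} The quadric $F(\gamma,\cdot,\cdot)$
contains $\Gamma$. It is nonzero for general $\gamma$, as $F\ne0$. So it has
rank at least $3$, and all the $c_j$ are nonzero. Consider the map
\[
P_\cT\dashrightarrow\p(V\oplus V^*),\qquad(\tau,p)\mapsto(p,A_\tau(p)).
\]
Its image is the graph of $df$, of dimension $5$. On the affine cones, the
image of its differential at $(\tau,x_i)$ projects onto $\ker\alpha_i$, and it
contains the image $(0,c_i\alpha_i)$ of $\delta_i$. So the map has constant
rank near $(\tau,x_i)$, and the image of a neighbourhood is a manifold $M$. A
line of $\Gamma_y$ lifts by $q\mapsto(q,H_pq)$, which gives (1).

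Let $\rho$ be the Jacobian of $M\to\p^5$. Its zero set is the image of the
section $x_i$. Along $\ell^\sharp$ it is the determinant of
$\cM\to V\otimes\OO_\ell(1)$, which gives (2).

A contracted line through $x^\sharp$ would be the fibre of the submersion
$\{\rho=0\}\to X$. The tangent direction of this fibre at the point given by
$\tau'$ is $(0,\alpha_i(\tau'))$. So the hyperplane $\alpha_i$ would stay
constant when $\tau$ moves with $x_i$ fixed. But $\delta_i$ moves $\ell$ out of
this hyperplane. This proves (3).
\end{proof}

We represent a section of $T_{\p^5}(2)$ along a linear space by a cubic map
with values in $V$, the value at $q$ being taken modulo $q$.

\begin{prop}\label{pencil}
Let $\cB\subset\cA_4$ be a family of dimension $4$ whose general member
satisfies \eqref{over}. For general $\tau\in\cT$, the one-dimensional part of
$X\cap\Pi_\tau$ is a reduced cubic $\{E=0\}$. There is a point
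$[z]\in X\cap\Pi_\tau$, not on this cubic, such that the lines of $\Pi_\tau$
through $[z]$ belong to $\cB$, with
\[
x_4=[z],\qquad v_\beta(q)=E(q)\,z .
\]
A general member of $\cB$ is a general member of such a pencil.
\end{prop}

\begin{proof}
After a finite covering, $\cB$ maps to the normalized family $\cT$, say by
$\beta\mapsto\tau(\beta)$. By Lemma~\ref{finite}, $P_\cB\to Y'$ is surjective
and generically finite. The line $\ell$ of a general $\tau$ lifts to $Y'$. Let
$D$ be the normalization of a component of its preimage in $P_\cB$ which
dominates $\ell$. It is a complete curve of pairs $(\beta,p)$ with
$p\in\ell\cap\ell_\beta$. Such curves cover a dense subset of $P_\cB$.

Fix a cubic form $E_0$ on $\ell$ with divisor $\tau$. For $(\beta,p)\in D$ with
$p\notin\tau$, we have $p\notin X$. So there is a unique cubic form $E_\beta$
on $\ell_\beta$ with divisor $\tau(\beta)$ and with $E_\beta(p)=E_0(p)$. Write
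$v_\beta(q)=E_\beta(q)z$, where the vector $z$ lies over $x_4$. This defines a
nonzero rational map $z\colon D\dashrightarrow V$, regular where
$p\notin\tau$. We claim that it is regular everywhere.

Let $w$ be a local parameter of $D$ at a point over $x_i$, and take $M$ and
$\rho$ from Lemma~\ref{chart}. The lines $\ell_w$ lift to a holomorphic family
of lines $\ell_w^\sharp$ of $M$. By (3), $\ell^\sharp_w\to\ell_w$ is an
isomorphism also for $w=0$. Choose cubic forms $\hat E_w$ with divisor
$\tau(\beta_w)$, holomorphic in $w$ and with $\hat E_0\neq0$. Write
\[
v_{\beta_w}=\hat E_w\,\hat z_w,\qquad \rho|_{\ell_w^\sharp}=w^k\rho_w,\quad
\rho_0\not\equiv0 .
\]

The equations of $X$ pull back to multiples of $\rho$. So they vanish modulo
$w^k$ on an open part of $\ell_w$, and hence on all of it. Thus the line over
$\CC[w]/(w^k)$ maps into $X$, and $s$ is defined on the whole of this line.
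Therefore $w^k$ divides $\hat z_w$.

For $w\ne0$, the triple $\tau(\beta_w)$ is a limit of general triples whose
lines belong to the same curve $\Gamma_y$. Each of these is the full scheme
intersection of its line with $X$, so it contains the divisor of $\rho$ on the
lifted line. In the limit, $\operatorname{div}\rho_w\le\tau(\beta_w)$. Hence
$\hat E_w/\rho_w$ is holomorphic in both variables near $x^\sharp$.

Finally, $E_0(p)$ is a unit times $\rho(p^\sharp)=w^k\rho_w(p^\sharp)$, by (2).
So $z=\hat z_w\hat E_w(p)/E_0(p)$ is holomorphic, as claimed.

It follows that $z$ is constant. The point $[z]\in X$ is not on $\ell$, because
$\ell$ is not a $4$-secant. The lines $\ell_\beta$ thus form the pencil through
$[z]$ in the plane $\gen{[z],\ell}$, and the general one meets $X$ in length at
least $3$ away from $[z]$. Since $\ell\cap X=\tau$, the one-dimensional part of
the intersection of $X$ with this plane is a reduced cubic $\{E=0\}$, which
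does not contain $[z]$. Scale $E$ so that $E|_\ell=E_0$; then
$E|_{\ell_\beta}=E_\beta$. Each $\alpha_i$ vanishes on $\ell$ and on the
tangent to the cubic at $x_i$, so the plane is $\Pi_\tau$.
\end{proof}

\begin{thm}\label{field}
There are a true filling family $\cB\subset\cA_4$ of dimension $4$ and a
section $v\in H^0(T_{\p^5}(2))$ such that $v|_{\ell_\beta}=v_\beta$ for all
$\beta\in\cB$. The zero scheme $Z(v)$ contains $X$, coincides with $X$ near a
general line of $\cB$, and contains no divisor. Moreover $X$ lies on no cubic,
and $h^1(\II_X(2))=1$.
\end{thm}

\begin{proof}
Take $\cT$ from Theorem~\ref{fill} and $\cB$ from Proposition~\ref{trace}. By
Proposition~\ref{pencil}, $\cB$ is true. Omitting any one of the four points
gives a true filling family of triples, contained in a component of $\cA_3$ of
dimension $5$. So Proposition~\ref{pencil} applies to each of the four points.

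Fix a general $\beta\in\cB$, with line $\ell$, and an index $i$. Near $\beta$,
the map $x_i\colon\cB\to X$ is a submersion. Its fibre over $x$ is a pencil
with centre $x$ in a plane $\Pi_i(x)$, and on this pencil
$v_\beta(q)=E_x(q)z_x$, with $[z_x]=x$ and $E_x(x)\neq0$. By
Lemma~\ref{focal}(2), $\Pi_i(x)$ meets $T_xX$ only at $x$. Hence the pairs
$(x,q)$ with $q\in\Pi_i(x)$ are local coordinates on $\p^5$ near $x_i$. In
these coordinates, $E_x(q)z_x$ is a holomorphic field, equal to a unit times
the radial field of the planes $\Pi_i(x)$. Its zero scheme is $X$.

At the other points of $\ell$, the map $P_\cB\to\p^5$ is a local isomorphism,
and the fields $v_\beta$ define a holomorphic field without zeros. We obtain a
section $v$ of $T_{\p^5}(2)$ on a neighbourhood of $\ell$.

A section of $\OO(m)$ near a line is a polynomial: its derivatives of order
$m+1$ are sections of $\OO(-1)$, so they vanish on all nearby lines. Apply this
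to $p\wedge v(p)$. The Koszul complex gives $p\wedge v(p)=p\wedge g(p)$ for a
cubic map $g\colon V\to V$. So $v$ extends to $\p^5$, and the assertions on
$Z(v)$ follow. A cubic containing $X$ would contain all the lines of $\cB$,
which is impossible.

Let $s'$ be any section of $\OO_X(2)$ which is not a quadratic form. With the
same $\cT$, it gives a family $\cB'$, a field $v'$, and a point $[z']$ of
$X\cap\Pi_\tau$ not on the cubic. On $\Pi_\tau$ the field $v=E(q)z$ vanishes
only on the cubic and at $[z]$. So $[z']=[z]$, and $\cB'$ has the same lines as
$\cB$. In particular $s'$ does not extend to the general line of $\cB$. Also
$v'=cv$ with $c\in\CC$, since $Z(v)$ contains no divisor. Then $s'-cs$ extends
to the general line of $\cB$, so it must be a quadratic form. Thus
$h^1(\II_X(2))=1$.
\end{proof}

In particular the lines of $\cB$ form a congruence of order one: the line
through a general point $p$ is $\gen{p,g(p)}$.

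\section{Threefolds of degree $7$ and $6$}\label{s4}

On the scheme $Z(v)$ we have $g(p)=\lambda(p)\,p$, with
$\lambda\in H^0(\OO_{Z(v)}(2))$. If $\lambda|_X$ were a quadratic form $q$, the
components of $g(p)-q(p)p$ would give a cubic containing $X$. So, by
Lemma~\ref{basic},
\begin{equation}\label{lambda}
\lambda|_C\ \text{is not the restriction of a quadratic form.}
\end{equation}

\begin{prop}\label{link}
The surface $S$ lies on a cubic. The curve $C$ is linked by two cubics to two
or three skew lines, and accordingly $(d,\pi)=(7,4)$ or $(6,1)$.
\end{prop}

\begin{proof}
Choose general coordinates $u_0,\dots,u_5$, with $S$ cut by $u_5=0$ and $C$ by
$L=\{u_4=u_5=0\}$. The component $g_5$ of $g$ vanishes on $S$. It is not zero
on $\{u_5=0\}$, because $v$ is not tangent to a general hyperplane.

Let $a$ be the number of lines of $\cB$ in $L$. By Kleiman's transversality
theorem it is finite, and these lines are general members. We have $a\ge1$.
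Indeed, in the notation of Lemma~\ref{focal}(2), the quotient $V/U\to\CC^2$
which sends $e_1,e_2$ to one basis vector and $e_3,e_4$ to the other induces an
isomorphism $T\to\operatorname{Hom}(U,\CC^2)$. So the $3$-spaces which contain
a line of $\cB$ are dense in the Grassmannian.

Let $\Theta\subset L$ be the scheme $g_4=g_5=0$, where $v$ is tangent to $L$.
It is supported on $Z(v)\cap L$ and on the $a$ lines, so it is a complete
intersection curve of degree $9$. Outside $Z(v)$ it is the preimage of the
Grassmannian of $L$ under $p\mapsto\gen{p,g(p)}$, so it is smooth there. Let
$C'$ be the curve residual to $C$ in $\Theta$. It does not contain $C$, since
$2d>9$.

Each of the $a$ lines $\ell$ is a connected component of $C'$. This needs
checking only at the points $x_i$, near which $Z(v)=X$. By the local form of
$v$, a second such line through $x_i$ would lie in $\Pi_i(x_i)$. Then $L$ would
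contain this plane, and infinitely many lines of $\cB$.

Next we show that $a\ge2$. Let $\Theta_0\neq C$ be a one-dimensional component
of $Z(v)\cap L$, and let $J\subset I$ be the ideals of $\Theta$ and of
$Z(v)\cap L$ at a general point of $\Theta_0$. Then $I$ is integral over $J$.
Otherwise, along some arc of $L$ tending to that point, the direction of $v$
would converge to a direction of $L$, and one of the $a$ lines would pass
through the point. At the generic point of $\Theta_0$, the ideal $J$ is a
complete intersection of colength $j\le9-d-1\le3$. So it has the form
$(\xi,\eta^j)$ in regular parameters, and is integrally closed. Hence $I=J$
there. It follows that the curve $\Theta'$ residual to the $a$ lines is a
subscheme of $Z(v)$. If $a=1$, then $\Theta'$ is arithmetically
Cohen--Macaulay, so $\lambda|_{\Theta'}$ is a quadratic form, against
\eqref{lambda}.

So $C'$ is the disjoint union of two lines and of a possibly empty curve of
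degree $7-d$. Liaison gives $\pi=p_a(C')+2d-9$. For $d=5$ we would have
$p_a(C')\le-2$ and $\pi<0$. The cases $d=7$ and $d=6$ are as stated.
\end{proof}

\subsection{Threefolds of degree $7$}

\begin{prop}\label{seven}
If $d=7$, then $X$ is of type \textup{(a)}.
\end{prop}

\begin{proof}
By liaison $h^1(\II_C(4))=0$, so $h^0(\II_C(4))=35-25=10$. By
Theorem~\ref{field}, $h^0(\II_S(3))\le h^0(\II_X(3))+h^1(\II_X(2))=1$. Hence
\[
h^0(\II_X(4))\le h^0(\II_S(4))\le 11 .
\]
The $15$ components of $p\wedge g(p)$ are quartics containing $X$. So there is
a four-dimensional space $W\subset\bigwedge^2V^*=H^0(\Omega_{\p^5}(2))$ which
annihilates $v$.

No nonzero element of $W$ is decomposable. Otherwise all the lines of $\cB$
would meet a fixed $\p^3$, necessarily at a focus, whereas the foci are general
points of $X$. So the kernels of the forms in $\p(W)$ are at most lines, and
they cannot cover $\p^5$. Thus $W\otimes\OO\to\Omega_{\p^5}(2)$ is generically
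injective. Its fourth exterior power is a section of
$\Omega^4_{\p^5}(8)=T_{\p^5}(2)$ proportional to $v$, hence a constant multiple
of $v$. The degeneracy scheme is therefore $Z(v)$. It has the expected
codimension two, so it is lCM of degree $c_2(\Omega_{\p^5}(2))=7$. Since it
contains $X$, it equals $X$.
\end{proof}

\subsection{Threefolds of degree $6$}

\begin{lem}\label{sixplanes}
If $d=6$, then $X$ is not covered by planes.
\end{lem}

\begin{proof}
Suppose that the planes $P_a$ cover $X$. A general $\beta\in\cB$ gives four
planes $\Pi_i$, meeting pairwise in $\ell$, and four cubics
$E_i\subset X\cap\Pi_i$.

Suppose that $E_1$ and $E_2$ each have a component contained in no $P_a$. A
general $P_a$ contains a general point of each of these two curves, so it meets
the $3$-space $\gen{\Pi_1,\Pi_2}$ in a line. These lines sweep out a surface,
which passes through a general point of $X$. It is not a plane, by
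Lemma~\ref{surf}(2). The spaces $\gen{\Pi_1,\Pi_2}$ fill $\p^5$, so this
contradicts Lemma~\ref{surf}(1).

Hence, for one of the families $\cT$ and general $\tau\in\cT$, the cubic of
$\Pi_\tau$ consists of three lines, lying in distinct planes $P_a,P_b,P_c$. Any
two of $a,b,c$ are independent. Indeed, if $b$ depended only on $a$, the lines
of $\cT$ with $a$ fixed would form a four-dimensional family in a hyperplane
containing $\gen{P_a,P_b}$. By \eqref{foci}, this hyperplane would contain $X$.

So two general planes meet, in a single point by Lemma~\ref{surf}(2). This
point is singular on $X$. As $X$ is not a cone, these points sweep out a
surface $\Sigma$. Since $\pi=1$, the curve $C$ has at most one singular point,
which is double. So $\Sigma$ is a plane, and over its general point the
normalization of $X$ is smooth and has at most two points. Two surfaces through
a point of a smooth threefold meet in a curve. So $P_a,P_b,P_c$ do not pass
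through one point, and the three lines form a triangle with vertices on
$\Sigma$. Then $\Pi_\tau=\Sigma\subset X$, which is absurd.
\end{proof}

\begin{prop}\label{six}
If $d=6$, then $X$ is of type \textup{(b)}, is nonsingular in codimension one,
and does not satisfy $S_2$.
\end{prop}

\begin{proof}
Let $\tilde X$ be a resolution of $X$, and let $\tilde S\supset\tilde C$ be the
preimages of $S$ and $C$. The genus $p_g$ of $\tilde C$ is $0$ or $1$. By
Kawamata--Viehweg vanishing,
$H^1(\OO_{\tilde X})\cong H^1(\OO_{\tilde S})\subset H^1(\OO_{\tilde C})$. If
this space were nonzero, the Albanese variety of $\tilde X$ would be an
elliptic curve. The curve $\tilde C$ would map isomorphically onto it, since
$\pi_1(\tilde C)\to\pi_1(\tilde X)$ is surjective. The fibres would then map to
planes, against Lemma~\ref{sixplanes}.

So the space is zero, and $h^0(\OO_{\tilde X}(1))=9-p_g$. If $p_g=0$, then $X$
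is a projection of a sextic threefold of minimal degree. This is a scroll in
planes, again a contradiction. Hence $p_g=1$, and $C$ is smooth. The complete
linear system maps $\tilde X$ onto a sextic $X^+\subset\p^7$ with elliptic
normal curve sections, and the projection $X^+\to X$ is finite and birational.
So $X^+$ is arithmetically Cohen--Macaulay and nonsingular in codimension one,
hence normal. As $X$ is linearly normal, it is not isomorphic to $X^+$ under
the projection. By Serre's criterion, $X$ does not satisfy $S_2$.
\end{proof}

\subsection{End of the proofs}\label{end}

We now drop the standing assumption on $X$.

\begin{lem}\label{cubic}
Let $Z\subset\p^{k+4}$, with $k=2$ or $3$, be a flat limit of smooth
$k$-dimensional linear sections of $\p^2\times\p^2\subset\p^8$. For every line
$\Lambda\subset\p^{k+4}$, there is a cubic cone with vertex $\Lambda$ which
contains $Z$.
\end{lem}

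\begin{proof}
The condition is closed, so we may take a general pencil $\Lambda$ of
$3\times3$ matrices $(m_{ij})$ and a general $\p^{k+4}$ containing it. In
suitable bases $\Lambda$ consists of diagonal matrices. The cubic
$m_{12}m_{23}m_{31}-m_{13}m_{21}m_{32}$ vanishes on the matrices of rank one,
and is a cone with vertex containing $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{field} and Propositions~\ref{link}, \ref{seven} and \ref{six} show
that (1) implies (2), (3) and the final assertions. The restriction sequence
shows that (2) implies (1). A threefold of type (a) has a resolution
\[
0\to\OO_{\p^5}(-2)^{\oplus4}\to\Omega_{\p^5}\to\II_X(2)\to0,
\]
which gives (1).

If $X$ is of type (b), then $S$ is the projection from a line of a normal
hyperplane section of a sextic del Pezzo threefold. This is a del Pezzo surface
with at most rational double points, or a cone over an elliptic normal sextic.
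In both cases it is a flat limit of smooth del Pezzo sextics, which are linear
sections of $\p^2\times\p^2$. By Lemma~\ref{cubic}, $S$ lies on a cubic, and
(2) holds.
\end{proof}

Corollary~\ref{lcm} is immediate.

\begin{proof}[Proof of Theorem~\ref{family}]
Let $X$ be the projection of $X^+=\p^1\times\p^1\times\p^1$ from a general line
$\Lambda$. By \cite{Mat}, it has only ordinary singularities: a smooth double
curve $D$ with finitely many pinch points. The quotient $\OO_{X^+}/\OO_X$ is an
invertible sheaf on $D$. It is classical that exactly one secant line of $X^+$
passes through a general point of $\p^7$, and that the tangent variety of $X^+$
is a quartic. So $D\cong\Lambda$, and its preimage is a double covering with
four branch points. Hence $\OO_{X^+}/\OO_X\cong\OO_{\p^1}(-2)$. The double
point formula for the sextic del Pezzo surface gives $\deg D=3$. Therefore
\[
h^0(\OO_X(2))\ge27-5>21,
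\]
and $X$ is of type (b) by Theorem~\ref{main}.

For the second assertion we use a theorem of Pinkham \cite{Pin} and M\'erindol
\cite{Mer}: for the cone over an elliptic normal sextic, the reduced base of
the semiuniversal deformation of negative weight is the cone over the Segre
variety $\p^1\times\p^2\subset\p^5$, with its standard grading. The coordinate
ring of a sextic del Pezzo threefold is a graded deformation, over $\CC^2$, of
the ring of a curve section. So it is induced by a linear map from $\CC^2$ to
this cone. Such maps form two irreducible families, one for each ruling of
$\p^1\times\p^2$.

The smooth sextic del Pezzo threefolds are $\p^1\times\p^1\times\p^1$ and the
smooth hyperplane section of $\p^2\times\p^2$ \cite{Fuj}. Both have every
elliptic normal sextic as a curve section, and they have different Betti
numbers. So they are the general members of the two families. By
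Lemma~\ref{cubic}, the threefolds of the second family project into cubics.
Hence a threefold of type (b) is a projection of a flat limit of
$\p^1\times\p^1\times\p^1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{higher}]
By (S1), $H^1(\II_X(2))$ injects into the corresponding group of a general
hyperplane section. So we may assume that $n=6$. Let $s\in H^0(\OO_X(2))$ not
be a quadratic form. By Theorem~\ref{field}, a general hyperplane contains a
four-dimensional family of $4$-secants with $v_\beta\ne0$. So $X$ has a
six-dimensional family of them. But the proof of Lemma~\ref{finite}, carried
out in $\p^6$, bounds this dimension by $5$.
\end{proof}

\begin{rmk}\label{correction}
The two families of sextics of \cite{DM} are of type (b), so they lie in the
single family of Theorem~\ref{family}. They are stated there to be lCM, on the
basis of a computer calculation. One can see that this is not so without using
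our results. They are nonsingular in codimension one and have Hilbert
polynomial $t^3+3t^2+2$, so $\chi(\OO_S)=-2$. If they were lCM, then $S$ would
be normal. Mumford's vanishing theorem would give
$h^1(\OO_S)\le h^1(\OO_C)=1$, and hence $\chi(\OO_S)\ge0$.
\end{rmk}

\begin{thebibliography}{DMS10}

\bibitem[AF01]{AF}
S.~I. Agafonov and E.~V. Ferapontov, \emph{Systems of conservation laws of
Temple class, equations of associativity and linear congruences in $\p^4$},
Manuscripta Math. \textbf{106} (2001), 461--488.

\bibitem[Aur88]{Aur}
A.~B. Aure, \emph{The smooth surfaces in $\p^4$ without apparent triple
points}, Duke Math. J. \textbf{57} (1988), 423--430.

\bibitem[DM07]{DM}
P. De Poi and E. Mezzetti, \emph{Congruences of lines in $\p^5$, quadratic
normality, and completely exceptional Monge--Amp\`ere equations},
arXiv:0710.5110.

\bibitem[DMS08]{DMS}
P. De Poi, E. Mezzetti and J.~C. Sierra, \emph{On the quadratic normality and
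the triple curve of three dimensional subvarieties of $\p^5$}, arXiv:0811.1515.

\bibitem[Fuj90]{Fuj}
T. Fujita, \emph{Classification theories of polarized varieties}, London Math.
Soc. Lecture Note Ser. 155, Cambridge Univ. Press, 1990.

\bibitem[GLP83]{GLP}
L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and
the equations defining space curves}, Invent. Math. \textbf{72} (1983),
491--506.

\bibitem[Han09]{Han}
F. Han, \emph{Geometry of genus $9$ Fano $4$-fold}, arXiv:0901.1054.

\bibitem[HM98]{HM}
J.-M. Hwang and N. Mok, \emph{Rigidity of irreducible Hermitian symmetric
spaces of the compact type under K\"ahler deformation}, Invent. Math.
\textbf{131} (1998), 393--418.

\bibitem[Mat73]{Mat}
J.~N. Mather, \emph{Generic projections}, Ann. of Math. \textbf{98} (1973),
226--245.

\bibitem[M\'er82]{Mer}
J.-Y. M\'erindol, \emph{Les singularit\'es simples elliptiques, leurs
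d\'eformations, les surfaces de del Pezzo et les transformations quadratiques},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 17--44.

\bibitem[MP96]{MP}
E. Mezzetti and D. Portelli, \emph{Threefolds in $\p^5$ with a $3$-dimensional
family of plane curves}, arXiv:alg-geom/9604002.

\bibitem[PLS87]{PLS}
T. Peternell, J. Le Potier and M. Schneider, \emph{Vanishing theorems, linear
and quadratic normality}, Invent. Math. \textbf{87} (1987), 573--586.

\bibitem[Pin74]{Pin}
H.~C. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action},
Ast\'erisque \textbf{20} (1974).

\bibitem[Sch90]{Sch}
M. Schneider, \emph{Vector bundles and low-codimensional submanifolds of
projective space: a problem list}, Topics in algebra, Part 2, Banach Center
Publ. 26, PWN, Warsaw, 1990, 209--222.

\bibitem[Seg48]{BS}
B. Segre, \emph{Sulle $V_n$ contenenti pi\`u di $\infty^{n-k}$ $S_k$, I, II},
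Rend. Accad. Naz. Lincei \textbf{5} (1948), 193--197, 275--280.

\bibitem[Seg21]{CS}
C. Segre, \emph{Le superficie degli iperspazi con una doppia infinit\`a di
curve piane o spaziali}, Atti R. Accad. Sci. Torino \textbf{56} (1921), 75--89.

\bibitem[Sev01]{Sev}
F. Severi, \emph{Intorno ai punti doppi impropri di una superficie generale
dello spazio a quattro dimensioni, e a' suoi punti tripli apparenti}, Rend.
Circ. Mat. Palermo \textbf{15} (1901), 33--51.

\end{thebibliography}
\end{document}
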